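\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Km}{\mathsf{K}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Ga}{G^{\mathrm{abs}}}
\DeclareMathOperator{\Tr}{Tr}
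\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{GOE Statistics for Random Geometric Graphs:\\ Adaptive Masks and Universality in Polynomial Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The random geometric graph on $n$ points of a sphere in $\R^d$ is obtained by thresholding a normalized Wishart matrix. At constant edge density, it is close to an Erd\H{o}s-R\'enyi graph in total variation only when $d\gg n^3$. We show that its local eigenvalue statistics are universal far below this threshold. For every $\kappa>0$, if $n^\kappa\le d\le n^{1/\kappa}$ and the average degree is at least $n^\kappa$, then at every bulk energy the correlation functions of the adjacency matrix converge to those of the Gaussian Orthogonal Ensemble. The same holds for inner-product kernel matrices with any fixed non-polynomial Lipschitz kernel. We also prove a local law down to the scale $n^{-1+\eps}$ and complete delocalization of bulk eigenvectors for general kernels, including the critical dimensions $n\asymp d^\ell$, where the density of states is not semicircular. The proof finds nearly independent signs on a sparse, data-dependent mask of Wishart entries, and controls the resolvent through a triangular system of equations for partial traces.
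\end{abstract}

\tableofcontents

\section{Introduction}

Wigner proposed that the eigenvalue spacings of a large and sufficiently complicated real symmetric matrix should be those of the Gaussian Orthogonal Ensemble (GOE). For matrices with independent entries this is now a theorem (see \cite{EY17} for the history). In particular, it holds for Erd\H{o}s-R\'enyi graphs whose average degree is any positive power of the number of vertices \cite{EKYY12,HLY15,LSY19}.

Many random matrices in statistics and network science contain much less randomness. Take $n$ independent points in $\R^d$ and apply a function to each entry of their Gram matrix. The identity function gives a Wishart matrix, a step function gives a random geometric graph, and other functions give the kernel matrices of machine learning. The dimension $d$ determines how dependent the entries are. Wishart matrices and dense geometric graphs converge in total variation to their independent counterparts exactly when $d\gg n^3$ \cite{JL15,BDER16}. Brennan, Bresler and Huang \cite{BBH21} showed that much smaller $d$ suffices if one sees only the entries in a sparse \emph{mask}.

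These theorems say nothing about the spectrum of the whole matrix once the geometry is detectable. When $d\ll n$, the $\binom n2$ entries are functions of only $nd$ variables, and one can ask whether any trace of GOE behavior survives. We prove that the local statistics survive completely, as soon as $d$ is a positive power of $n$. For example, the sign pattern of a Wishart matrix of rank $n^{0.01}$ has GOE correlation functions in the bulk of its spectrum.

Masks are what make this possible. Relaxation to the GOE requires only a tiny amount of independent noise, and a mask whose degree is a small power of $n$ can supply it. We use the pairs whose inner product is very close to the threshold. Each such edge can be switched on or off by a small motion of one latent point, which usually leaves all other edges intact. The second ingredient is a local law. Here the usual concentration of quadratic forms fails, because a row of the matrix is a function of one $d$-dimensional vector. We identify the obstruction as a finite family of partial traces of the resolvent and show that they are small.

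\paragraph{Organization.}
Section~\ref{sec:results} states the results. Section~\ref{sec:overview} collects the probabilistic tools and outlines the proofs. Section~\ref{sec:univ} deduces universality from the local law, and Section~\ref{sec:local} proves the local law. Appendix~\ref{app} contains the proofs of the lemmas in Section~\ref{sec:overview}.

\subsection{Related Work}

The limiting spectral distribution of inner-product kernel matrices was found by Cheng and Singer \cite{CS13} for $d\asymp n$; see also Do and Vu \cite{DV13}, and Fan and Montanari \cite{FM19} for the operator norm. Lu and Yau \cite{LY22} and Misiakiewicz \cite{Mis22} treated $n\asymp d^\ell$, and Dubova et al.\ \cite{DLMY23} treated general polynomial scalings and latent distributions. Cao and Zhu \cite{CZ25} proved a semicircle law for sparse geometric graphs. The expansion in spherical harmonics and the limiting equation that we use come from this literature. Its results concern scales much larger than the eigenvalue spacing. Dettmann, Georgiou and Knight \cite{DGK17} observed GOE statistics numerically in low-dimensional geometric graphs. To our knowledge, no proof of bulk universality was available for these models outside the range where total variation comparison applies.

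That range is now well understood. After \cite{BDER16,BBN20,LMSY22}, work of Du et al.\ \cite{DMS26a,DMS26b} and Hunter, Milojevi\'c and Sudakov \cite{HMS26} on the detection conjecture has established the threshold $d\asymp(np\log(1/p))^3$ for edge density $p$ when the average degree is polynomial. Bangachev and Bresler \cite{BB25} sandwich the geometric graph between two Erd\H{o}s-R\'enyi graphs when $d$ exceeds $np$ by logarithmic factors. This transfers monotone properties, but not eigenvalue correlations. Universality theorems for correlated entries, such as \cite{EKS19}, assume a decay of correlations that we cannot invoke here.

We follow the three-step strategy of Erd\H{o}s, Schlein and Yau \cite{EY17}, and use the theorem of Landon, Sosoe and Yau \cite{LSY19} on Dyson Brownian motion. Comparing a switching with Dyson Brownian motion is an idea of Bauerschmidt et al.\ \cite{BHKY17} for random regular graphs. The near independence of sparse sets of Wishart entries is the theme of \cite{BBH21}. We do not use their theorems, since our mask depends on the data and the unmasked entries are also observed. Our partial traces are relatives of the contractions in the fourth moment theorem \cite{NP05}.

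\subsection{Notation}

Fix $\kappa\in(0,1)$. Throughout,
\begin{equation}\label{eq:standing}
n^\kappa\le d\le n^{1/\kappa},\qquad n^{-1+\kappa}\le p\le 1 .
\end{equation}
Constants $c,C>0$ do not depend on $n$. We write $|\cdot|$ for the Euclidean norm of a vector or tensor and $\|\cdot\|_2$ for an $L^2$ norm. The GOE matrix $M$ has off-diagonal variance $1/n$ and diagonal variance $2/n$, and is independent of everything else. For a symmetric matrix $H$ and $\eta=\im z>0$, put $G=(H-z)^{-1}$, $\Ga=(GG^*)^{1/2}$ and $s=n^{-1}\Tr G$.

An event holds with high probability if it fails with probability $O(n^{-D})$ for every $D$. We write $X\prec Y$ if $|X|\le n^\eps Y$ with high probability for every $\eps>0$, uniformly in all indices. For a family $X_K$ indexed by a degree cutoff $K$, we write $X_K\prec^*Y$ if for all $\eps,D$ we have $\P(|X_K|>n^\eps Y)=O(n^{-D})$ for each fixed $K\ge K_0(\eps,D)$. For a quantity that does not depend on $K$, the two notions coincide.

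\section{Convergence of Local Spectral Statistics to the GOE}\label{sec:results}

Let $x_1,\dots,x_n$ be independent and uniform on the sphere $\Sph\subset\R^d$ of radius $\sqrt d$. The variables $W_{ij}=\la x_i,x_j\ra/\sqrt d$ are the off-diagonal entries of a Wishart matrix with normalized columns. Let $w$ have the law of $W_{12}$. For $f:\R\to\R$, possibly depending on $n$, we abbreviate $f(x,y)=f(\la x,y\ra/\sqrt d)$.

\begin{definition}[Kernel matrices and geometric graphs]
The matrix $\Km(f)$ has zero diagonal and off-diagonal entries $n^{-1/2}f(W_{ij})$. The kernel $f$ is \emph{$p$-admissible} if $\E|f(w)|^k\le C_kp^{1-k/2}$ for every integer $k\ge2$. For $p\le1/2$, the \emph{random geometric graph} has adjacency matrix $A_{ij}=\mathbf 1\{W_{ij}\ge\tau\}$, $i\ne j$, where $\P(w\ge\tau)=p$.
\end{definition}

Thus $A/\sqrt{np(1-p)}=\Km(f)$ for the $p$-admissible kernel $f=\mathbf 1_{[\tau,\infty)}/\sqrt{p(1-p)}$. At $p=1/2$, the matrix $A$ is exactly the off-diagonal sign pattern of a Wishart matrix.

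\subsection{The Density of States}

Let $P_k$ be the orthonormal polynomials for the law of $w$, and let $N_k$ be the dimension of the space $\cH_k$ of spherical harmonics of degree $k$. Write $f=\sum_{k\ge0}c_kP_k$ and $\gamma_k=c_k\sqrt{n/N_k}$. Let $m=m(z)$ be the unique solution in the upper half plane of
\begin{equation}\label{eq:sce}
\cD(m):=\frac1m+z+\sum_{k\ge0}\frac{c_k^2\,m}{1+\gamma_km}=0 .
\end{equation}
It is the Stieltjes transform of a freely infinitely divisible probability law \cite{BV93}.

\begin{definition}[Bulk energies]
An energy $E=E_n$ is in the \emph{$\kappa$-bulk} if $|E|\le1/\kappa$ and $\kappa\le\im m(z)\le|m(z)|\le1/\kappa$ whenever $|\re z-E|\le\kappa$ and $0<\im z\le1$. We set $\varrho(E)=\pi^{-1}\im m(E+i0)$.
\end{definition}

To interpret this, let $\ell$ be the largest integer with $d^{\ell-1/2}<n$. In the bulk, the terms of \eqref{eq:sce} with $k<\ell$ are negligible, and those with $k>\ell$ are close to $c_k^2m$. So the law is asymptotically a free convolution of a semicircle law with a centered Marchenko-Pastur law. For a geometric graph with $p\to0$, it is the semicircle law on $[-2,2]$. For fixed $p$ and $d=n^\alpha$, it is a semicircle law if $1/\alpha$ is not an integer.

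\begin{definition}[GOE statistics]
For a matrix $H$ with eigenvalues $\lambda_1,\dots,\lambda_n$ and $O\in C_c^\infty(\R^k)$, let
\[
\mathcal C_O(H,E,\varrho)=\E\sum_{i_1,\dots,i_k\text{ distinct}}O\big(n\varrho(\lambda_{i_1}-E),\dots,n\varrho(\lambda_{i_k}-E)\big).
\]
We say that $H$ \emph{has GOE statistics at $E$ with density $\varrho$} if $\mathcal C_O(H,E,\varrho)-\mathcal C_O(M,0,1/\pi)\to0$ for every $k$ and $O$.
\end{definition}

No averaging over the energy is involved in this definition.

\subsection{Result for Random Geometric Graphs}

\begin{theorem}\label{thm:rgg}
Suppose \eqref{eq:standing} holds with $p\le1/2$, and $E$ is in the $\kappa$-bulk. Then $A/\sqrt{np(1-p)}$ has GOE statistics at $E$ with density $\varrho(E)$.
\end{theorem}

The theorem imposes no relation between $d$ and the average degree $np$. It therefore covers the regime where the geometry is detectable, as well as the regime $d\ll np$, which sandwiching does not reach.

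\subsection{Results for General Kernels}

\begin{theorem}\label{thm:lip}
Let $f$ be a fixed locally Lipschitz function that is not a polynomial and satisfies $|f'(u)|\le C(1+|u|)^C$ almost everywhere. Suppose $n^\kappa\le d\le n^{1/\kappa}$ and $E$ is in the $\kappa$-bulk. Then $\Km(f)$ has GOE statistics at $E$ with density $\varrho(E)$.
\end{theorem}

Examples include $\max(u,0)$, $|u|$ and $\tanh u$. Both theorems rest on the following local law, which needs no regularity of the kernel.

\begin{theorem}\label{thm:local}
Suppose \eqref{eq:standing} holds, $f$ is $p$-admissible and $E$ is in the $\kappa$-bulk. Let $H=\Km(f)+\sqrt t\,M$ with $0\le t\le n^{-1/2}$, and fix $\eps>0$. Then, simultaneously for all $z$ with $|\re z-E|\le\kappa$ and $n^{-1+\eps}\le\eta\le n$,
\[
\max_{i,j}|G_{ij}-m\delta_{ij}|\prec\Psi:=\frac1{\sqrt{n\min(\eta,1)}}+\frac1{d^{1/4}}+\frac1{\sqrt{np}} .
\]
Moreover, the unit eigenvectors $v$ with eigenvalue in $[E-\kappa,E+\kappa]$ satisfy $\|v\|_\infty\prec n^{-1/2}$.
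\end{theorem}

We do not treat the spectral edges, subpolynomial $d$, or universality for polynomial kernels.

\section{Technical Overview}\label{sec:overview}

\subsection{Spherical Harmonics and Approximate Independence}

For fixed $k$ we have $N_k\asymp d^k$, and $Z_k(x,y)=\sqrt{N_k}P_k(x,y)$ is the reproducing kernel of $\cH_k$, with $Z_k(x,x)=N_k$. Write $f_k=c_kP_k$, and define $f_{\le K}$ and $f_{>K}$ by summation. By hypercontractivity on the sphere \cite{MW82}, all moments of a Hilbert space valued polynomial $R$ of bounded degree are comparable. Hence $|R(x)|\prec\|R\|_2$ for an independent uniform $x\in\Sph$, and $f_{>K}$ is $p$-admissible whenever $f$ is.

The next four lemmas are proved in Appendix~\ref{app}. The first is deterministic.

\begin{lemma}[Stability]\label{lem:stab}
Let $\|f\|_2\le C$, let $E$ be in the $\kappa$-bulk, and let $|\re z-E|\le\kappa$. Then $\im m\asymp|m|\asymp(1+\eta)^{-1}$ and $|m'(z)|\le C$. If $|\zeta-m|\le c|m|$, then
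\[
|1+\gamma\zeta|\ge c(1+|\gamma\zeta|)\quad\text{for all }\gamma\in\R,\qquad |\zeta-m|\le C|m|^2|\cD(\zeta)| .
\]
Changing $f$ by $o(1)$ in $L^2$ changes $m$ by $o(1)$, uniformly for $\eta\le1$.
\end{lemma}

The second says that the high-degree part of one entry is almost orthogonal to any function of a few other entries in its row.

\begin{lemma}[Approximate Independence]\label{lem:indep}
Fix $v,a,D$, and let $x$ be uniform on $\Sph$ and independent of $x_1,\dots,x_n$.
\begin{enumerate}
\item Let $\|g\|_2\le C$ and let $K\ge K_0(v,a,D)$ be fixed. With probability $1-O(n^{-D})$,
\[
|\E_x[g_{>K}(x,x_j)\psi(x)]|\le n^{-D}\|\psi\|_2
\]
for all $j$ and all $\psi$ that are products of a polynomial of degree at most $a$ and a function of at most $v$ inner products $\la x,x_k\ra$ with $k\ne j$.
\item Let $\psi_1,\dots,\psi_v\ge0$ be kernels each of whose moments is polynomially bounded in $n$. With high probability, $\E_x\prod_l\psi_l(x,x_{j_l})\le2\prod_l\E\psi_l(w)+n^{-D}$ for all distinct $j_1,\dots,j_v$.
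\end{enumerate}
\end{lemma}

Let $\Phi_k$ be the $n\times N_k$ matrix whose $j$th row is $n^{-1/2}$ times the values at $x_j$ of an orthonormal basis of $\cH_k$. Let $\Phi_{\le k}=(\Phi_0,\dots,\Phi_k)$ and $\ff_a(x)=n^{-1/2}(f_a(x,x_j))_{j\le n}$. Call a degree $k$ \emph{low} if $d^k\le n/\log^3n$.

\begin{lemma}[Norm Bounds]\label{lem:norm}
Let $f$ be $p$-admissible and $H=\Km(f)+\sqrt tM$ with $t\le1$. Fix $k$ and $a$.
\begin{enumerate}
\item With high probability, $\|\Phi_{\le k}^\top\Phi_{\le k}-I\|_\op\le C(\alpha+\alpha^2)$, where $\alpha=(d^k/n)^{1/2}\log n$.
\item If $\|g\|_2\le C$ and $g$ has no components of degree less than $k$, then the Gram matrix of the functions $g(\cdot,x_j)$, $j\le n$, has operator norm $\prec1+n/d^k$.
\item $\|H-\sum_{k\text{ low}}\gamma_k\Phi_k\Phi_k^\top\|_\op\prec1$.
\item $\|\ff_a(\cdot)^\top v\|_2\prec n^{-1/2}(|v|+|Hv|)$, simultaneously for all $v\in\mathbb C^n$.
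\end{enumerate}
\end{lemma}

\begin{lemma}[Large Deviations]\label{lem:ld}
Let $g$ be $p$-admissible, let $x$ be as above, and put $\xi_k=g_{>K}(x,x_k)$. Let $B$ be a matrix and let $R_1,\dots,R_n$ be Hilbert space valued polynomials of degree at most a fixed $a$, all independent of $x$. Then
\begin{align}
\Big|\frac1{\sqrt n}\sum_k\xi_kR_k(x)\Big|&\prec^*\Big(\frac1n\sum_k\|R_k\|_2^2\Big)^{1/2}+\frac{\max_k\|R_k\|_2}{\sqrt{np}},\label{eq:ld1}\\
\Big|\frac1n\sum_{k,l}B_{kl}\xi_k\xi_l-\|g_{>K}\|_2^2\frac{\Tr B}n\Big|&\prec^*\max_{k\ne l}|B_{kl}|+\Big(\frac1{\sqrt d}+\frac1{\sqrt{np}}\Big)\max_k|B_{kk}| .\label{eq:ld2}
\end{align}
\end{lemma}

These lemmas also apply, with the same proofs, when one of the points is removed.

\subsection{Proof Outline of Universality}

\paragraph{Step 1: Adding Noise.}
By the local law and \cite{LSY19}, adding $\sqrt TM$ with $T=n^{-1+\eps}$ produces GOE statistics. It remains to show that the original matrix already behaves as if it contained this noise.

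\paragraph{Step 2: Removing Noise on a Mask.}
While adding GOE noise, we deform the kernel so as to remove an equal amount of noise. For geometric graphs the deformation is supported on the pairs nearest to the threshold. A measure-preserving switching gives an approximate integration by parts formula for these entries. Since the mask is an expander, the two second-order terms cancel. For Lipschitz kernels, integration by parts on the sphere replaces the switching.

\subsection{Proof Outline of the Local Law}

The Schur complement formula requires the quadratic form of a resolvent at a fresh row to concentrate. Lemma~\ref{lem:ld} handles the high-degree part of the row. The remaining parts are polynomials $Q_{ab}(x,x)$, where $Q_{ab}(x,y)=\ff_a(x)^\top G\,\ff_b(y)$. Their fluctuations are governed by the partial traces of the tensor $Q_{ab}$, and the Hilbert-Schmidt norm of $G$ bounds these too weakly. We instead expand $Q_{ab}$ over the rows of $H$. This gives an equation for the $r$-fold partial trace whose error involves only partial traces of lower order, so that we can induct on $r$.

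\section{Main Universality Argument}\label{sec:univ}

In this section we assume Theorem~\ref{thm:local}. Fix the order $k$ of the correlation function and a small $\eps>0$, and let $T=n^{-1+\eps}$. Constants $C$ in exponents $n^{C\eps}$ depend only on $k$. For bounded real $y_1,\dots,y_k$, let
\[
F(H)=\prod_{l=1}^k\im s(z_l),\qquad z_l=E+y_l/n+in^{-1-\eps}.
\]

\begin{proposition}[Comparison]\label{prop:comp}
Let $f$ be the kernel of Theorem~\ref{thm:rgg} or Theorem~\ref{thm:lip}, with $p=1$ in the latter case. There are $p$-admissible kernels $f^t$, $0\le t\le T$, with $f^0=f$ and $\sup_t\|f^t-f\|_2\to0$, such that $H_t=\Km(f^t)+\sqrt tM$ satisfies
\[
\Big|\frac{d}{dt}\E F(H_t)\Big|\le n^{1+C\eps-\kappa/8}.
\]
\end{proposition}

\subsection{Reducing to the Comparison Estimate}

We use the following special case of \cite[Theorem 2.2]{LSY19}.

\begin{theorem}[Landon, Sosoe and Yau]\label{thm:lsy}
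Let $0<\eps<1/4$ and $T=n^{-1+\eps}$. Let $V$ be deterministic and symmetric with $\|V\|_\op\le n^C$. Suppose its Stieltjes transform satisfies $c\le\im s_V(z)\le C$ for $|\re z-E|\le n^{-1/4}$ and $n^{-1+\eps/2}\le\im z\le10$. Then $V+\sqrt TM$ has GOE statistics at $E$ with density $\pi^{-1}\im m_T(E+i0)$, where $m_T$ is the unique solution in the upper half plane of $m_T(z)=s_V(z+Tm_T(z))$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:rgg} and \ref{thm:lip}]
By Lemma~\ref{lem:stab}, $E$ is in the $\kappa/2$-bulk of every $f^t$. By Theorem~\ref{thm:local}, with high probability $V=\Km(f^T)$ satisfies the hypotheses of Theorem~\ref{thm:lsy}, and $s_V=m+o(1)$ on the region appearing there. For $z=E+i\eta$ with $\eta\le T$, the map $\zeta\mapsto s_V(z+T\zeta)$ therefore sends a disc of radius $o(1)$ about $m(E+i0)$ into itself. Its fixed point is $m_T(z)$. Hence $H_T$ has GOE statistics at $E$ with density $\varrho(E)$.

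Let $\phi\in C_c^\infty(\R)$. Convolving $\phi$ with the Poisson kernel of width $n^{-\eps}$ changes its value at $y$ by at most $Cn^{-\eps}/(1+y^2)$. So for $H\in\{H_0,H_T\}$,
\[
\Big|\sum_i\phi(n(\lambda_i-E))-\frac1\pi\int\phi(y)\im s(E+y/n+in^{-1-\eps})\,dy\Big|\le Cn^{-\eps}\im s(E+i/n).
\]
Since $\eta\im s(E+i\eta)$ is nondecreasing, the local law gives $\im s(E+i/n)\prec1$. The linear statistic itself is $\prec1$ for the same reason. If $\eps$ is small in terms of $k$ and $\kappa$, Proposition~\ref{prop:comp} now shows that a product of at most $k$ such statistics has the same expectation for $H_0$ and $H_T$, up to $o(1)$. By inclusion-exclusion, the same holds for $\mathcal C_O$ when $O$ is a product function. Such functions determine vague convergence of the correlation measures, which proves the theorems.
\end{proof}

We record some bounds for the proof of Proposition~\ref{prop:comp}. We have
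\begin{equation}\label{eq:dyadic}
\Ga_{jj}(z)\le C+C\sum_{r\ge0:\ 2^r\eta\le2}\im G_{jj}(\re z+i2^r\eta).
\end{equation}
The local law and monotonicity thus give $\max_j\Ga_{jj}(z_l)\le n^{3\eps}$ with high probability. It follows that the entries of $G$ and of $G^2/n$ are at most $n^{C\eps}$. Let $\partial_{ij}$ denote differentiation in the symmetric pair of entries $(i,j)$. Then
\begin{equation}\label{eq:deriv}
\text{all derivatives of $F$ of order at most three are bounded by $n^{C\eps}$.}
\end{equation}
By the resolvent identity, \eqref{eq:deriv} persists under any perturbation whose entries have $\ell^1$ norm at most $n^{-4\eps}$. The derivatives are always polynomially bounded, so exceptional events can be ignored in expectations. Gaussian integration by parts gives
\begin{equation}\label{eq:flow}
\frac d{dt}\E F(H_t)=\sum_{i<j}\E\Big[\frac{\partial_tf^t(W_{ij})}{\sqrt n}\,\partial_{ij}F+\frac1{2n}\partial_{ij}^2F\Big]+O(n^{C\eps}),
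\end{equation}
where the error comes from the diagonal of $M$.

\subsection{Switching on an Adaptive Mask}

Put $\Delta=n^{\kappa/4}$, $\omega=\Delta/(2n)$ and $q=\sqrt{np(1-p)}$. Let $\upsilon(u)=\P(w\ge u)$, and define
\[
\chi(u)=\operatorname{sign}(p-\upsilon(u))\,\mathbf 1\{|\upsilon(u)-p|\le\omega\},\qquad \Xi_{ij}=\chi(W_{ij}),\qquad\Xi_{ii}=0.
\]
The support of $\Xi$ is our mask. Its average degree is about $\Delta$, and $\Xi_{ij}$ is $+1$ on its edges of $A$ and $-1$ on its non-edges.

\begin{lemma}[Switching]\label{lem:switch}
For $i\ne j$ there is a measure-preserving involution $\iota$ of $\Sph^n$ that is the identity when $\Xi_{ij}=0$, and otherwise flips $A_{ij}$ and the sign of $\Xi_{ij}$. The number $\nu$ of other pairs at which $A$ or $\Xi$ changes satisfies $\nu\prec1$ and $\E\nu\prec\omega\Delta d^{-1/2}$.
\end{lemma}

\begin{proof}
Write $x_i=W_{ij}x_j/\sqrt d+(d-W_{ij}^2)^{1/2}y$ with $y$ a unit vector orthogonal to $x_j$. The variable $\upsilon(W_{ij})$ is uniform and independent of $y$ and the other points. When $\Xi_{ij}\ne0$, let $\iota$ move only $x_i$, keeping $y$ fixed and replacing $\upsilon(W_{ij})$ by $2p-\upsilon(W_{ij})$. This preserves the measure.

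The density of $w$ is $1+o(1)$ times the standard Gaussian density on $[-\log n,\log n]$. Hence it lies between $cp$ and $Cp\log n$ within distance $1/\log n$ of $\tau$. So $W_{ij}$ moves by at most $C\omega/p$. For $j'\notin\{i,j\}$, along this motion
\[
\frac{dW_{ij'}}{dW_{ij}}=\frac{\la x_j,x_{j'}\ra}d-\frac{W_{ij}\la y,x_{j'}\ra}{\sqrt{d(d-W_{ij}^2)}}\prec d^{-1/2}.
\]
The pair $(A_{ij'},\Xi_{ij'})$ changes only if $W_{ij'}$ crosses one of the three discontinuities of $\chi$. Given $x_i$ and $x_j$, these events are independent over $j'$, each with probability $\prec\omega d^{-1/2}$. Thus $\nu$ is conditionally binomial with mean $\prec\Delta d^{-1/2}$. Finally, $\P(\Xi_{ij}\neq0)=2\omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:comp} for geometric graphs]
Let $\beta=q^2/\Delta$ and $f^t=f-\beta t\chi/\sqrt{p(1-p)}$. Then $\beta T\le n^\eps/\Delta$, the kernels are admissible, and $H_t=(A-\beta t\,\Xi)/q+\sqrt tM$. By Lemma~\ref{lem:switch},
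\[
2\,\E[\Xi_{ij}\partial_{ij}F(H_t)]=\E\big[\Xi_{ij}\big(\partial_{ij}F(H_t)-\partial_{ij}F(H_t\circ\iota)\big)\big].
\]
The map $\iota$ changes entry $(i,j)$ by $-\Xi_{ij}(1-2\beta t)/q$, and changes the other entries by $O(\nu/q)$ in $\ell^1$. Taylor expansion and \eqref{eq:deriv} give
\[
\E[\Xi_{ij}\partial_{ij}F]=\frac1{2q}\E[\Xi_{ij}^2\partial_{ij}^2F]+O\Big(n^{C\eps}\frac\omega q\Big(\beta T+\frac1q+\frac\Delta{\sqrt d}\Big)\Big).
\]
Substituting in \eqref{eq:flow},
\begin{equation}\label{eq:cancel}
\frac d{dt}\E F(H_t)=\frac12\sum_{i<j}\E\big[S_{ij}\,\partial_{ij}^2F\big]+O(n^{1+C\eps-\kappa/4}),\qquad S_{ij}=\Big(\frac1n-\frac{\Xi_{ij}^2}\Delta\Big)\mathbf 1\{i\ne j\}.
\end{equation}

The kernel $\chi^2/\sqrt{2\omega}$ is $2\omega$-admissible. Its constant coefficient is $\sqrt{2\omega}$, and its other low-degree coefficients are $\prec\sqrt\omega$, so the corresponding $\gamma$'s are $\prec\sqrt{\Delta/d}\le1$. Lemma~\ref{lem:norm}(a,c), with $\kappa/4$ in place of $\kappa$, yields $\|S\|_\op\prec\Delta^{-1/2}$.

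Next, $\partial_{ij}^2F$ is a linear combination, with coefficients $O(n^{C\eps})$ not depending on $i,j$, of terms $B_{ij}B'_{ij}$ and $B_{ii}B'_{jj}$. Here $B,B'$ range over $G(z_l)$, $G(z_l)^2/n$ and their conjugates. By the spectral theorem and the bound on $\Ga_{jj}$, each $B_{ij}$ is an inner product of a vector depending on $i$ and a vector depending on $j$, both of norm at most $n^{C\eps}$. Taking tensor products, the same is true of each term. Hence $|\sum_{i,j}S_{ij}\partial^2_{ij}F|\le n^{1+C\eps}\|S\|_\op$ with high probability, and \eqref{eq:cancel} gives the claim.
\end{proof}

\subsection{Integration by Parts for Lipschitz Kernels}

\begin{proof}[Proof of Proposition~\ref{prop:comp} for Lipschitz kernels]
Choose a large constant $K$, and then a much larger constant $a$ such that the $a$th Hermite coefficient of $f'$ is nonzero. This is possible because $f$ is not a polynomial. Then $\varsigma=\E[(1-w^2/d)P_a(w)f'(w)]$ converges to a nonzero limit. Let
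\[
h(u)=\tfrac{d-1}d\,uP_a(u)-(1-u^2/d)P_a'(u),\qquad f^t=f-th/(2\varsigma).
\]
Fix $i$, write $x=x_i$ and $W_j=W_{ij}$, and let $\nabla$ be the spherical gradient in $x$. Then $h(W_j)=-\operatorname{div}(P_a(W_j)\nabla W_j)$ and $\la\nabla W_j,\nabla W_{j'}\ra=(\la x_j,x_{j'}\ra-W_jW_{j'})/d$. For $j,j'\ne i$ define
\[
\cE_{jj'}=P_a(W_j)\,(f^t)'(W_{j'})\la\nabla W_j,\nabla W_{j'}\ra-\varsigma_t\delta_{jj'},
\]
where $\varsigma_t=\varsigma+O(t)$ is chosen to center the diagonal. Put $\cE(B)=\sum_{j,j'}\cE_{jj'}B_{jj'}$. Write the sum in \eqref{eq:flow} as half a sum over ordered pairs and integrate by parts in $x_i$. This reduces the proposition to showing, for each $i$, that
\begin{equation}\label{eq:goal}
n^{-1}\E\big|\cE\big((\partial_{ij}\partial_{ij'}F)_{j,j'}\big)\big|\le n^{C\eps}\vartheta,\qquad\vartheta=(d^{-1}+n^{-1})^{1/2}.
\end{equation}

Let $H'$ be the minor of $H_t$ without row and column $i$. Split $(f^t)'=\Pi'+\xi$, where $\xi=((f^t)')_{>K}$ and $\Pi$ is a centered polynomial. For a vector $v$ put $S_v(x)=\sum_jv_j\Pi(x,x_j)$. In degrees $1\le r\le K-1$ the coefficients of $\Pi$ and $f^t$ agree, because their difference is proportional to $\E[\xi P_r'(1-w^2/d)]=0$. Parts (d) and (b) of Lemma~\ref{lem:norm}, the latter for degrees $K$ and $K+1$, give $\|\nabla S_v\|_2\le C\|S_v\|_2\prec|v|+|H'v|$.

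We claim that, outside an event of negligible probability, every matrix $B$ with rows $B_j$ satisfies
\begin{equation}\label{eq:second}
\E_x|\cE(B)|^2\le n^\eps\Big[\frac{\|B\|_\HS^2}d+\Big(1+\frac nd\Big)\sum_j|B_{jj}|^2+\sum_j\big\|\la\nabla W_j,\nabla S_{B_j}\ra\big\|_2^2\Big].
\end{equation}
Consider first the off-diagonal terms containing $\xi$, and expand their square. By Lemma~\ref{lem:indep}(a), products in which some index occurs only once are negligible. The other products give the first term, since $\la\nabla W_j,\nabla W_{j'}\ra\prec d^{-1/2}$. The diagonal terms containing $\xi$, with $\varsigma_t$ subtracted, are values of a centered kernel. They give the second term by Lemma~\ref{lem:norm}(b). The terms containing $\Pi'$ sum to $\sum_jP_a(W_j)\la\nabla W_j,\nabla S_{B_j}\ra$, where the inner products are polynomials of degree at most $K+2$. Lemma~\ref{lem:indep}(a) removes the cross terms, and hypercontractivity gives the third term.

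Let $(\lambda_\alpha,v_\alpha)$ be the eigenpairs of $H'$. Lemma~\ref{lem:norm}(a) gives $\sum_j\la\nabla W_j,\nabla S\ra^2\prec(1+n/d)|\nabla S|^2$ for every function $S$. So \eqref{eq:second} implies
\begin{equation}\label{eq:pair}
\E_x|\cE(v_\alpha v_{\alpha'}^\top)|^2\le n^\eps\Big[\frac1d+\sum_jv_\alpha(j)^2L_{j\alpha'}\Big],\qquad\sum_jL_{j\alpha'}\prec n\vartheta^2(1+\lambda_{\alpha'}^2),
\end{equation}
for some $L_{j\alpha'}\ge0$. The local law passes to $G'=(H'-z)^{-1}$ by the identity $G'_{jj'}=G_{jj'}-G_{ji}G_{ij'}/G_{ii}$. With $\mu_\alpha=(1+|\lambda_\alpha|)/(n|\lambda_\alpha-z_1|)$, it follows from \eqref{eq:dyadic} and $\|H'\|_\HS^2\prec n$ that, with high probability,
\begin{equation}\label{eq:weights}
\sum_\alpha\mu_\alpha v_\alpha(j)^2\le n^{C\eps-1},\qquad\sum_\alpha\mu_\alpha(1+|\lambda_\alpha|)\le n^{C\eps}.
\end{equation}
Let $\rr$ be the off-diagonal part of row $i$ of $H_t$. By \eqref{eq:ld1} and Lemma~\ref{lem:norm}(d), $|\la v_\alpha,\rr\ra|\prec n^{-1/2}(1+|\lambda_\alpha|)$.

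We have $ns=\Tr G'+G_{ii}(1+\rr^\top G'^2\rr)$ and $G_{ii}^{-1}=H_{ii}-z-\rr^\top G'\rr$. Hence the Hessian in \eqref{eq:goal} is a combination, with coefficients $O(n^{C\eps})$, of matrices $B$ and $(B\rr)(B'\rr)^\top$, where $B,B'$ range over $G'(z_l)$, $G'(z_l)^2/n$ and their conjugates. For the rank-one terms,
\[
n^{-1}|\cE((B\rr)(B'\rr)^\top)|\le n^{C\eps}\sum_{\alpha,\alpha'}\mu_\alpha\mu_{\alpha'}|\cE(v_\alpha v_{\alpha'}^\top)|
\]
with high probability. The expectation is $O(n^{C\eps}\vartheta)$ by \eqref{eq:pair}, \eqref{eq:weights} and Cauchy-Schwarz in $\alpha$. For the terms $B$, split the spectrum according to whether $|\lambda_\alpha-E|\le\kappa/4$. These eigenvectors are delocalized, so \eqref{eq:pair} bounds their contribution by $n^{C\eps}\vartheta$. The remaining part $B^{\rm far}$ satisfies $\|B^{\rm far}\|_\HS^2+\|H'B^{\rm far}\|_\HS^2\le Cn$, so \eqref{eq:second} bounds its contribution by $n^{C\eps}\vartheta$ as well. This proves \eqref{eq:goal}.
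\end{proof}

\section{Proof of the Local Law}\label{sec:local}

All degrees in this section are bounded independently of $n$.

\subsection{Partial Traces}

We identify $u\in\cH_a$ with the traceless symmetric tensor for which $u(x)=\la u,x^{\otimes a}\ra$. Then $|u|\asymp\|u\|_2$. Let $u[x^r]$ be the contraction of $r$ indices of $u$ with $x$, so that $u[x^a]=u(x)$. A tensor $Q\in\cH_a\otimes\cH_b$ has $a$ left and $b$ right indices. The \emph{partial trace} $\Tr_rQ$ contracts $r$ left indices with $r$ right indices, and is zero if $r>\min(a,b)$. It is \emph{full} if $a=b=r$. Note that $|\Tr_r(u\otimes u')|\le|u||u'|$.

Let $Y_k(x)$ be the orthogonal projection of $x^{\otimes k}$ onto the traceless symmetric tensors. Up to constants of order one, $Y_k(x)$ equals $Z_k(x,\cdot)$, and its coordinates form an orthonormal basis of $\cH_k$. For $x\in\Sph$, the standard formula for harmonic projection reads
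\begin{equation}\label{eq:harm}
Y_k(x)=\sum_{i\le k/2}\frac{(-d)^i\,k!}{2^i\,i!\,(k-2i)!\prod_{j=1}^i(d+2k-2-2j)}\,\mathrm{Sym}\big(x^{\otimes(k-2i)}\otimes I^{\otimes i}\big).
\end{equation}
The coefficients are bounded. Inverting this triangular relation expresses $x^{\otimes k}$ as a bounded combination of the tensors $\mathrm{Sym}(Y_{k-2i}(x)\otimes I^{\otimes i})$.

\begin{lemma}\label{lem:tensor}
\begin{enumerate}
\item For $Q\in\cH_a\otimes\cH_b$ and $r\le a$, we have $Q(\cdot,x)[x^r]=\sum_{i=0}^rR_i(x)$, where $R_i$ is a polynomial with $\|R_i\|_2\le C|\Tr_iQ|$. Also $R_r(x)=\alpha_{r,b}(\Tr_rQ)(\cdot,x)$ for a bounded constant $\alpha_{r,b}$. If $a=b=r$, then $R_r=\E_xQ(x,x)$.
\item For $r\le\min(a,b)$ there are linear maps $L_i$ of bounded norm such that, for $u\in\cH_a$ and $x\in\Sph$,
\[
\Tr_r\big(u\otimes Z_b(x,\cdot)\big)=\sum_{i=0}^{\min(r,b-r)}L_i\big(u[x^{r-i}]\otimes Y_{b-r-i}(x)\big).
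\]
\item Simultaneously for all tensors $v_j$, $\;|\frac1n\sum_jv_j\otimes Y_e(x_j)|\prec(1+d^e/n)^{1/2}\max_j|v_j|$. If $e\le k$ and $d^k\le n$, then simultaneously for all tensor valued polynomials $R$ of degree at most $k$,
\[
\Big|\frac1n\sum_jR(x_j)\otimes Y_e(x_j)-\E_x[R(x)\otimes Y_e(x)]\Big|\prec(d^k/n)^{1/2}\|R\|_2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), expand $x^{\otimes(r+b)}$ by the inverse of \eqref{eq:harm}. Since $Q$ is traceless on each side, a term survives only if every copy of $I$ joins a left index to a right index. With $i$ copies, the result is a contraction of $\Tr_iQ$ with $Y_{r+b-2i}(x)$. This has the stated norm, and has mean zero unless $r+b=2i$.

For (b), expand $Y_b(x)$ by \eqref{eq:harm} and project the $b-r$ free right indices onto traceless symmetric tensors. The projection does not change the left side. A copy of $I$ on two contracted indices is killed by $u$, and a copy on two free indices is killed by the projection. In a surviving term, each of the $i$ copies merely relabels an index of $u$, leaving $u[x^{r-i}]\otimes x^{\otimes(b-r-i)}$. Under the projection, the last factor may be replaced by $Y_{b-r-i}(x)$.

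Part (c) follows from Lemma~\ref{lem:norm}(a).
\end{proof}

\subsection{A Priori Bounds}

Fix $\sigma>0$ such that $\Psi\le n^{-3\sigma}$ for all $\eta\ge n^{-1+\eps}$. Let $\Lambda(z)=\max_{i,j}|G_{ij}-m\delta_{ij}|/|m|$. Let $\Omega(z)$ be the event that $\Lambda(\re z+iy)\le n^{-\sigma}$ for all $y\in[\eta,n]$. The main task is the following self-improving estimate.

\begin{proposition}\label{prop:boot}
For each $z$ in the domain of Theorem~\ref{thm:local}, $\mathbf 1_{\Omega(z)}\Lambda(z)\prec\Psi$.
\end{proposition}

Until its proof is complete, all bounds are understood on $\Omega(z)$. We never condition on this event. Large deviation bounds are applied given a minor of $H$, and their right sides are then estimated on $\Omega(z)$.

Let $G^{(j)}$ be the resolvent of the minor without row and column $j$, extended by zeros. Let $\rr_j$ be the $j$th column of $H$ with its diagonal entry set to zero. Define
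\[
u_j^a=\ff_a(\cdot)^\top Ge_j,\qquad U_j^a=\ff_a(\cdot)^\top G^{(j)}\rr_j,\qquad Q_{ab}(x,y)=\ff_a(x)^\top G\,\ff_b(y),
\]
and define $u_k^{a,(j)}$ and $Q_{ab}^{(j)}$ with $G^{(j)}$ in place of $G$. The identities $G=G^{(j)}+Ge_je_j^\top G/G_{jj}$ and $Ge_j=G_{jj}(e_j-G^{(j)}\rr_j)$ give
\begin{align}
u_j^a&=G_{jj}\big(n^{-1/2}f_a(\cdot,x_j)-U_j^a\big),\qquad Q_{ab}-Q_{ab}^{(j)}=u_j^a\otimes u_j^b/G_{jj}.\label{eq:ident}
\end{align}
Expanding $\ff_b$ over its coordinates gives
\begin{equation}\label{eq:rows}
Q_{ab}=\frac{\gamma_b}n\sum_ju_j^a\otimes Z_b(x_j,\cdot).
\end{equation}

We have $|G_{jj}|\asymp|m|$ and $|G^{(j)}_{kl}|\le C|m|$. Ward's identity gives $|Ge_j|^2=\im G_{jj}/\eta$. For $\eta\le1$ we use $HGe_j=e_j+zGe_j$. For $\eta\ge1$ we use $|HGe_j|\le|He_j|/\eta\prec1/\eta$. Lemma~\ref{lem:norm}(d) then yields
\begin{equation}\label{eq:u}
|u_j^a|\prec|m|\Psi,\qquad|u_k^{a,(j)}|\prec\Psi .
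\end{equation}
By the same lemma, $|Q_{ab}|\prec n^{-1}\|(1+H^2)G\|_\HS$. Expanding in eigenvectors, $|\Tr_rQ_{ab}|\prec n^{-1}\Tr[(1+H^2)\Ga]$. Now $(1+\lambda^2)/|\lambda-z|\le C(1+|\lambda|+|\lambda-z|^{-1})$ and $\|H\|_\HS^2\prec n$. With \eqref{eq:dyadic} and \eqref{eq:ident}, this gives
\begin{equation}\label{eq:Q}
|Q_{ab}|\prec\Psi,\qquad|\Tr_rQ_{ab}|\prec1,\qquad|\Tr_r(Q_{ab}-Q_{ab}^{(j)})|\prec\Psi^2 .
\end{equation}

Off its $j$th coordinate, decompose the row as
\begin{equation}\label{eq:split}
\rr_j=\sum_{b\le K}\ff_b(x_j)+\boldsymbol\xi+\sqrt t\,\mathbf g,
\end{equation}
where $\boldsymbol\xi$ comes from $f_{>K}$ and $\mathbf g$ is a column of $M$. Consider coordinate $k$ of $G^{(j)}$ applied to each part. The polynomial parts give $u_k^{b,(j)}(x_j)\prec\Psi$. The bound \eqref{eq:ld1} gives $(G^{(j)}\boldsymbol\xi)_k\prec^*\Psi$, and the Gaussian part is $\prec\Psi$. Therefore
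\begin{equation}\label{eq:off}
|G_{jk}|\prec|m|\Psi\quad(j\ne k),\qquad|G^{(j)}_{kl}-G_{kl}|\prec\Psi^2\quad(k,l\ne j).
\end{equation}
Next, apply \eqref{eq:ld1} with $R_k(x)=u_k^{a,(j)}[x^r]$, whose $L^2$ norm is $\prec\Psi$ by \eqref{eq:u}. The Gaussian part is again $\prec\Psi$, so for $r\le a$,
\begin{equation}\label{eq:U}
\Big|U_j^a[x_j^r]-\sum_{b\le K}Q_{ab}^{(j)}(\cdot,x_j)[x_j^r]\Big|\prec^*\Psi .
\end{equation}
Since $Q^{(j)}_{ab}$ is independent of $x_j$, Lemma~\ref{lem:tensor}(a), hypercontractivity and \eqref{eq:Q} give $|U_j^a[x_j^r]|\prec1$. Also $|f_a(\cdot,x_j)[x_j^r]|\le Cd^{r/2}$. By \eqref{eq:ident},
\begin{equation}\label{eq:crude}
|u_j^a[x_j^r]|\prec|m|\big(1+\sqrt{d^r/n}\big).
\end{equation}

\subsection{Bounding the Partial Traces}

\begin{lemma}\label{lem:partial}
Every partial trace that is not full satisfies $|\Tr_rQ_{ab}|\prec\Psi$.
\end{lemma}

\begin{proof}
The case $r=0$ is in \eqref{eq:Q}, so let $r\ge1$. Recall that $\ell$ satisfies
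\begin{equation}\label{eq:ell}
d^{\ell-1}<nd^{-1/2},\qquad d^{\ell+1}\ge nd^{1/2}.
\end{equation}
By \eqref{eq:rows} and Lemma~\ref{lem:tensor}(b),
\begin{equation}\label{eq:main}
\Tr_rQ_{ab}=\gamma_b\sum_iL_i\Big(\frac1n\sum_ju_j^a[x_j^{r-i}]\otimes Y_{b-r-i}(x_j)\Big).
\end{equation}

\emph{Case 1: $\max(a,b)>\ell$.} By symmetry assume $a\le b$. Then $r<b$, since the trace is not full. Using $|\gamma_b|\le C\sqrt{n/d^b}$, Lemma~\ref{lem:tensor}(c) and \eqref{eq:crude},
\[
|\Tr_rQ_{ab}|\prec\big(n/d^b+d^{-r}\big)^{1/2}\big(1+\sqrt{d^r/n}\big)\le C\big(d^{-1/4}+n^{-1/2}\big).
\]

\emph{Case 2: $a,b\le\ell$.} Then $r<\ell$. Let $\Theta_r=\max_{a,b\le\ell}|\Tr_rQ_{ab}|$, including a full trace if there is one. We show that $\Theta_r\prec\Psi$ for all $r<\ell$ by induction on $r$. Fix $a,b$ with $r\le a,b\le\ell$, and define
\[
R(x)=\sum_{b'\le\ell}\alpha_{r,b'}(\Tr_rQ_{ab'})(\cdot,x).
\]
This polynomial has degree at most $\ell-1$, and $\|R\|_2\le C\Theta_r$. Define $R^{(j)}$ in the same way from $Q^{(j)}$.

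Insert Lemma~\ref{lem:tensor}(a) into \eqref{eq:U}. By \eqref{eq:Q}, the partial traces of $Q^{(j)}$ may be compared with those of $Q$. The terms of right degree greater than $\ell$ are $\prec\Psi$ by Case 1. The terms with fewer than $r$ contractions are $\prec\Psi$ by induction. Hence
\[
|U_j^a[x_j^{r-i}]|\prec\Psi\quad(i\ge1),\qquad|U_j^a[x_j^r]-R^{(j)}(x_j)|\prec\Psi,\qquad|R^{(j)}(x_j)|\prec\Theta_r+\Psi .
\]
The polynomial $R$ depends on $x_j$, so we compare it with $R^{(j)}$ directly. By \eqref{eq:ident}, \eqref{eq:u}, \eqref{eq:crude} and \eqref{eq:ell},
\[
|R(x_j)-R^{(j)}(x_j)|\le C\sum_{r\le b'\le\ell}\frac{|u_j^a|\,|u_j^{b'}[x_j^{b'-r}]|}{|G_{jj}|}\prec\Psi .
\]
Also $|n^{-1/2}f_a(\cdot,x_j)[x_j^{r-i}]|\le C\sqrt{d^{\ell-1}/n}\le C\Psi$ for $i\ge0$, and $|G_{jj}-m|\le n^{-\sigma}|m|$. So \eqref{eq:ident} gives
\[
|u_j^a[x_j^{r-i}]|\prec|m|\Psi\quad(i\ge1),\qquad|u_j^a[x_j^r]+mR(x_j)|\prec|m|(\Psi+n^{-\sigma}\Theta_r).
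\]
Substitute these bounds in \eqref{eq:main}. All degrees involved are at most $\ell-1$, so both parts of Lemma~\ref{lem:tensor}(c) apply, and
\begin{equation}\label{eq:empirical}
\Big|\Tr_rQ_{ab}+m\gamma_bL_0\big(\E_x[R(x)\otimes Y_{b-r}(x)]\big)\Big|\prec|m\gamma_b|(\Psi+n^{-\sigma}\Theta_r).
\end{equation}

To identify the expectation, use the reproducing property
\[
Q_{ab}=\E_x\Big[\sum_{b'\le\ell}Q_{ab'}(\cdot,x)\otimes Z_b(x,\cdot)\Big].
\]
Apply $\Tr_r$, and then Lemma~\ref{lem:tensor}(b) and (a). Every resulting term other than $L_0(\E_x[R\otimes Y_{b-r}])$ involves a partial trace of order less than $r$. By induction,
\[
\big|\Tr_rQ_{ab}-L_0\big(\E_x[R(x)\otimes Y_{b-r}(x)]\big)\big|\prec\Psi .
\]
With \eqref{eq:empirical}, this gives $|1+m\gamma_b|\,|\Tr_rQ_{ab}|\prec|m\gamma_b|(\Psi+n^{-\sigma}\Theta_r)$. By Lemma~\ref{lem:stab}, $|1+m\gamma_b|\ge c|m\gamma_b|$. Maximizing over $a,b$ gives $\Theta_r\prec\Psi+n^{-\sigma}\Theta_r$, and hence $\Theta_r\prec\Psi$.
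\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

\begin{proof}[Proof of Proposition~\ref{prop:boot}]
Let $\theta_a=\E_xQ_{aa}(x,x)$. Lemmas~\ref{lem:tensor}(a) and \ref{lem:partial}, with \eqref{eq:Q} and \eqref{eq:U}, give
\begin{equation}\label{eq:conc}
|Q_{ab}^{(j)}(x_j,x_j)-\delta_{ab}\theta_a|\prec\Psi,\qquad|U_j^a(x_j)-\theta_a|\prec\Psi .
\end{equation}
By \eqref{eq:rows} and the reproducing property, $\theta_a=\gamma_an^{-1}\sum_ju_j^a(x_j)$. Since $f_a(x_j,x_j)=c_a\sqrt{N_a}$, the identity \eqref{eq:ident} gives $|\theta_a-s(c_a^2-\gamma_a\theta_a)|\prec|m\gamma_a|\Psi$. As $|s-m|\le n^{-\sigma}|m|$, Lemma~\ref{lem:stab} yields
\begin{equation}\label{eq:theta}
\Big|\theta_a-\frac{c_a^2s}{1+\gamma_as}\Big|\prec\Psi .
\end{equation}

Let $\mathbf p$ be the polynomial part in \eqref{eq:split}. Then
\[
\rr_j^\top G^{(j)}\rr_j=2\mathbf p^\top G^{(j)}\rr_j-\mathbf p^\top G^{(j)}\mathbf p+\boldsymbol\xi^\top G^{(j)}\boldsymbol\xi+2\sqrt t\,\mathbf g^\top G^{(j)}\boldsymbol\xi+t\,\mathbf g^\top G^{(j)}\mathbf g .
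\]
By \eqref{eq:conc}, the first two terms equal $\sum_{a\le K}\theta_a$ up to $\prec\Psi$. By \eqref{eq:ld2} and \eqref{eq:off}, the third equals $s\sum_{a>K}c_a^2$ up to $\prec^*\Psi$. The fourth is $\prec^*\Psi$, because the coordinates of $G^{(j)}\boldsymbol\xi$ are. The fifth is $\prec t\le\Psi$ by the Hanson-Wright inequality.

For $a>K\ge\ell$ we have $|\gamma_a|\le Cd^{-1/4}$. The Schur complement formula $G_{jj}^{-1}=H_{jj}-z-\rr_j^\top G^{(j)}\rr_j$ and \eqref{eq:theta} therefore give
\[
\Big|\frac1{G_{jj}}+z+\sum_{a\ge0}\frac{c_a^2s}{1+\gamma_as}\Big|\prec\Psi .
\]
Here $\prec^*$ has become $\prec$, because the left side does not depend on $K$. All the $G_{jj}^{-1}$ are thus equal up to $\prec\Psi$. Hence $|G_{jj}-s|\prec|m|^2\Psi$ and $|\cD(s)|\prec\Psi$. Lemma~\ref{lem:stab} gives $|s-m|\prec|m|^2\Psi$. Together with \eqref{eq:off}, this proves the proposition.
\end{proof}

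\begin{proof}[Proof of Theorem~\ref{thm:local}]
At $\eta=n$, both $G$ and $mI$ equal $-I/z$ up to $\prec n^{-3/2}$, since $\|H\|_\op\le\|H\|_\HS\prec\sqrt n$. So $\Lambda\le n^{-2\sigma}$ there with high probability. The function $\Lambda$ is $n^5$-Lipschitz on the domain. Apply Proposition~\ref{prop:boot} on a lattice of spacing $n^{-10}$ and take a union bound. With high probability, $\Omega(z)$ implies $\Lambda(z)\le n^{-2\sigma}$ at every lattice point, which in turn implies $\Omega$ at the next point below. By induction, $\Omega(z)$ holds throughout the lattice. The proposition and the Lipschitz bound then give the local law.

For an eigenpair $(\lambda,v)$, we have $v(j)^2\le\eta\im G_{jj}(\lambda+i\eta)$. Taking $\eta=n^{-1+\eps}$ with $\eps$ arbitrarily small proves delocalization.
\end{proof}

\appendix
\section{Deferred Proofs from Section~\ref{sec:overview}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
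For $\eta\le1$, the size of $m$ is given by the definition of the bulk. For $\eta\ge1$, use $|m|\le1/\eta$ and the monotonicity of $\eta\im m$. In the disc $|\zeta-m|\le c|m|$ we have $\im\zeta\ge c|\zeta|$. The first inequality follows, since $|1+\gamma\zeta|\ge\max(\im\zeta/|\zeta|,|\gamma|\im\zeta)$.

Put $\zeta_k=m/(1+\gamma_km)$, $S=\sum c_k^2|\zeta_k|^2$ and $b=\im m/|m|^2\ge c$. Then $\im\zeta_k=b|\zeta_k|^2$. The imaginary part of \eqref{eq:sce} reads $b=\eta+bS$, so $S\le1$. By Cauchy-Schwarz,
\[
\re\big(-m^2\cD'(m)\big)=1-S+2\sum_kc_k^2(\im\zeta_k)^2\ge1-S+\frac{2b^2S^2}{\|f\|_2^2}\ge c .
\]
Also $|\cD''|\le C|m|^{-3}$ in the disc. This proves the second inequality, and the bound on $m'=-1/\cD'(m)$.

Finally, the derivative of the $k$th summand of $\cD(\zeta)$ with respect to $c_k$ is $O(|c_k|)$ in the disc. So changing $f$ by $o(1)$ changes $\cD$ by $o(1)$ there. The last claim follows from Rouch\'e's theorem and uniqueness of the solution.
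\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:indep}]
For (a), fix $j$ and a set $J\not\ni j$ of at most $v$ indices. Let $V$ be the span of $\{x_k:k\in J\}$, and write $x=x_V+x_\perp$. Let $\mathcal U\subset L^2(\Sph)$ be the sum of the isotypic components, for the orthogonal group of $V^\perp$, that correspond to harmonics of degree at most $a$. Every $\psi$ in the statement that uses the indices $J$ lies in $\mathcal U$. The projection $\Pi_{\mathcal U}$ commutes with the projections onto the spaces $\cH_k$.

Each element of $\mathcal U\cap\cH_k$ is a combination of products, of total degree $k$, of a monomial in $x_V$, a power of $|x_\perp|^2$, and a harmonic in $x_\perp$ of degree at most $a$. So $\dim(\mathcal U\cap\cH_k)\le(k+1)^v(d+1)^a$. Since $x_j$ is independent of $V$, the reproducing property gives
\[
\E_{x_j}\|\Pi_{\mathcal U}\,g_{>K}(\cdot,x_j)\|_2^2=\sum_{k>K}c_k(g)^2\,\frac{\dim(\mathcal U\cap\cH_k)}{N_k}\le Cd^{a-K}.
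\]
Here we used $N_k\ge\binom{k+d-2}k$, and that $\binom{k+d-2}k/(k+1)^v$ increases with $k$ when $d\ge2^v+2$. Markov's inequality and a union bound over $j$ and $J$ prove (a).

For (b), with high probability all $|W_{jk}|\le\log n$. The matrix $\Sigma=(\la x_{j_l},x_{j_{l'}}\ra/d)_{l,l'}$ is then $I+O(d^{-1/2}\log n)$. The vector $y=(\la x,x_{j_l}\ra/\sqrt d)_l$ has density proportional to $(1-y^\top\Sigma^{-1}y/d)^{(d-v-2)/2}$. On $[-\log n,\log n]^v$, this density is $1+o(1)$ times the product of its marginals. The complement has probability $e^{-c\log^2n}$ and is handled by H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:norm}]
The rows of $\Phi_{\le k}$ are independent and have squared norm $O(d^k/n)$, and $\E\Phi_{\le k}^\top\Phi_{\le k}=I$. Part (a) is therefore the matrix Bernstein inequality \cite{Tro12}.

For (b), the Gram matrix is $\sum_rc_r(g)^2(n/N_r)\Phi_r\Phi_r^\top$. The terms with $k\le r\le K$ are bounded by (a). For large $K$, the sum of the others has bounded diagonal entries, and negligible off-diagonal entries by Lemma~\ref{lem:indep}(a).

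For (c), let $g$ be $f$ with its low components removed. The matrix in question differs from $\Km(g)$ by $\sqrt tM$ and a bounded multiple of $I$. Consider a block of $\Km(g)$ with disjoint row and column sets, and condition on the points indexing the columns. The rows are independent. Their norms are $\prec1$, by Rosenthal's inequality and $np\ge1$. By (b), their second moment matrices have norm $\prec1/n$. Truncating the rows and applying the matrix Chernoff inequality \cite{Tro12} shows that the block has norm $\prec1$. Repeatedly halving $[n]$ writes $\Km(g)$ as a sum of $O(\log n)$ matrices, each a direct sum of such blocks and their transposes. This proves (c).

For (d), note that $\|\ff_a(\cdot)^\top v\|_2=n^{-1/2}|\gamma_a\Phi_a^\top v|$. If $a$ is not low, then $|\gamma_a|\|\Phi_a\|_\op\prec1$ by (a). If $a$ is low, then (a) shows that the combined low-degree matrix $\Phi$ has all singular values at least $1/2$. Hence $|\gamma_a\Phi_a^\top v|\le2|\sum_{k\text{ low}}\gamma_k\Phi_k\Phi_k^\top v|$, which is $\prec|v|+|Hv|$ by (c).
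\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ld}]
Fix a large integer $h$, and then take $K$ large enough for Lemma~\ref{lem:indep}(a). We bound $2h$-th moments over $x$ and apply Markov's inequality.

Expand the $2h$-th power of the left side of \eqref{eq:ld1}, and group equal indices into blocks. A term with a block of size one is negligible by Lemma~\ref{lem:indep}(a), since the $R_k$ contribute a polynomial of degree at most $2ha$. In the other terms, use $|R_k(x)|\prec\|R_k\|_2$ and Lemma~\ref{lem:indep}(b). After summing over its index, a block of size $e\ge2$ contributes
\[
\prec n^{-e/2}p^{1-e/2}\sum_k\|R_k\|_2^e\le\Big(\frac1n\sum_k\|R_k\|_2^2\Big)\Big(\frac{\max_k\|R_k\|_2}{\sqrt{np}}\Big)^{e-2}.
\]
Multiplying over the blocks proves \eqref{eq:ld1}.

For the off-diagonal part of \eqref{eq:ld2}, the expansion has $4h$ indices. Terms with a block of size one are again negligible. Terms with $v\le2h$ blocks contribute at most $Cn^{-2h}n^vp^{v-2h}\max_{k\ne l}|B_{kl}|^{2h}$, and $(np)^{v-2h}\le1$.

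For the diagonal part, put $\tilde g=g_{>K}^2-\|g_{>K}\|_2^2$. The kernel $\sqrt p\,\tilde g$ is $p$-admissible. Applying \eqref{eq:ld1} to it, with constant polynomials and a new cutoff $K'$, bounds the contribution of $\tilde g_{>K'}$ by $(np)^{-1/2}\max_k|B_{kk}|$. The remaining coefficients $\E[\tilde gP_r]$, $1\le r\le K'$, are $\prec1$, because $\E|\tilde g|\le C$ and $P_r(w)\prec1$. By Lemma~\ref{lem:norm}(b) and hypercontractivity, each of these components contributes $\prec(n^{-1/2}+d^{-1/2})\max_k|B_{kk}|$.
\end{proof}

\end{document}
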